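\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\hf}{\mathbf f}
\newcommand{\hg}{\mathbf g}
\newcommand{\hh}{\mathbf h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
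\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\bar G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Pl}{\mathrm{Pl}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title{Non-vanishing of $p$-adic families of diagonal cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unbalanced triple product $p$-adic $L$-function of three Hida families is non-zero when the finite local root numbers are $+1$ and the two non-dominant families do not have complex multiplication. Consequently the three-variable diagonal class is not torsion, the central values are non-zero for almost all weights in the unbalanced range, and the generalised diagonal cycles have infinite order for almost all balanced weights in the family.

\medskip\noindent
{\bf\em R\'esum\'e}. --- On montre que la fonction $L$ $p$-adique du produit triple de trois familles de Hida est non nulle lorsque les signes locaux aux places finies valent $+1$ et que les deux familles non dominantes sont sans multiplication complexe. On en d\'eduit que la classe diagonale \`a trois variables n'est pas de torsion.
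\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article shows that the three-variable family of diagonal classes of Darmon and Rotger \cite{DR2} (see also \cite{BSV}) is non-trivial. Their reciprocity law carries this class to the triple product $p$-adic $L$-function of three Hida families, but does not exclude that both are zero. By analogy with Greenberg's conjecture for a single Hida family \cite{Gr}, one expects the central values in such a family to be generically non-zero unless a sign forces them to vanish. Our main result is a statement of this kind.

\begin{main}
Let $p$ be an odd prime and let $\hf,\hg,\hh$ be primitive $p$-adic Hida families whose tame characters have trivial product. Assume that the local root numbers of their triple product at the primes $q\ne p$ are all $+1$, and that neither $\hg$ nor $\hh$ has complex multiplication. Fix $\ell,m\ge2$ and an arithmetic point $x$ of weight $\ell+m$. Then, for all but finitely many arithmetic points $z$ of weight $m$, the central value of the self-dual twist of $L(\hf_x\otimes\hg_y\otimes\hh_z,s)$ is non-zero for all but finitely many arithmetic points $y$ of weight $\ell$.
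\end{main}

The condition on root numbers is automatic if no prime divides all three tame levels. Under the hypotheses needed to construct the objects in question, the theorem implies that the $p$-adic $L$-function is non-zero, that the diagonal class is not torsion, and that the cycles of \cite{DR1} have infinite order for a set of balanced weights of density one in the family.

The proof leaves the ordinary locus and works with all newforms of fixed weight, fixed tame level and arbitrary ramification at $p$. Those of level $\Gamma(p^n)$ account for a space of dimension about $p^{3n}$, and we call a set of newforms \emph{thin} if it accounts for only $O(p^{2n})$. Section \ref{sec:back} sets up this language. It also deduces from a theorem of Hida that the Galois conjugates of infinitely many members of a non-CM family never form a thin set.

In \S\ref{sec:padic} we fix an ordinary form of the dominant weight and one of the other two forms. The vanishing of the trilinear period is then a Zariski closed condition on the third form. Completed cohomology shows that a closed set is either thin or \emph{thick}, the latter being a strong form of positive density.

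Section \ref{sec:thick} contains the main new ingredient, Theorem \ref{thm:thick}: if one form is fixed and the other two range over \emph{arbitrary} thick sets, then some trilinear period is non-zero. Nothing is known about these sets beyond their size, so a trace formula cannot isolate them. We study instead the kernels of the corresponding projectors on a product of two modular curves. A random walk shows that only the part of these kernels lying near Hecke correspondences matters, and that part can be computed and is positive.

Finally, \S\ref{sec:L} combines these results. It first proves that, with one ordinary form fixed, almost all triple product central values of $p$-power level are non-zero (Corollary \ref{cor:level}). It then specialises to Hida families (Theorems \ref{thm:hida} and \ref{thm:final}).

The argument may be compared with the proofs of Mazur's conjecture on Heegner points by Vatsal \cite{Va} and Cornut \cite{Co}, which also combine Galois conjugation, as in Rohrlich \cite{Ro}, with rigidity in homogeneous dynamics. There the Galois orbits are orbits of a torus and can be described explicitly. For a non-CM family only a lower bound for their size is available, and this is why arbitrary thick sets have to be treated. Earlier non-vanishing results for triple products come from averages over all newforms of a given level \cite{FW,Gu}, or from factorisations when two of the families have complex multiplication \cite{Hs}. Diagonal cycles in algebraic families of curves, a question of a different nature, are studied in \cite{SS}.

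Several of the tools are borrowed. The interpolation in \S\ref{sec:padic} is a variant of Loeffler's $p$-adic $L$-functions over universal deformation spaces \cite{Lo}. The counting arguments rest on results of Harris \cite{Har,CE} and Hida \cite{Hi1,Hi2}, and no novelty is claimed for them. Writing sums of squares of triple periods as integrals over a product space follows Bernstein and Reznikov \cite{BR}, and Proposition \ref{prop:QE} adapts the time-averaging proof of quantum ergodicity in the level aspect \cite{ALM,BLL}.

The method is ineffective. It does not apply when some finite local root number is $-1$, nor when $\hg$ or $\hh$ has complex multiplication. When both do, the conclusion can fail (Remark \ref{rem:CM}).

\section{Background}\label{sec:back}

\subsection{Basic notations}

Throughout, $p$ is an odd prime and $\bar\Q$ is embedded in $\C$ and in $\bar\Q_p$. Put $G=\mathrm{GL}_2$, $\bG=\mathrm{PGL}_2$ and
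$$X=\bG(\Q)\backslash\bG(\A),\qquad [\SL_2]=\SL_2(\Q)\backslash\SL_2(\A).$$
Let $\A^p=\R\times\A_f^p$ be the ad\`eles away from $p$. Write $a(y)=\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)$ and $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, and let $R(g)$ denote right translation. For $n\ge1$ set
$$P_n=\ker\big(\SL_2(\Z_p)\to\SL_2(\Z/p^n\Z)\big),\qquad d_n=[P_1:P_n]=p^{3(n-1)}.$$
We also view $P_1$ as an open subgroup of $\bG(\Q_p)$. Haar measures give volume $1$ to $P_1$, to $\bG(\Z_q)$ for $q\neq p$, to $X$ and to $[\SL_2]$.

A \emph{cuspidal representation of weight} $k\ge2$ is the unitary automorphic representation $\pi$ generated by a newform $\sum a_n(\pi)\mathsf q^n$ of weight $k$. The same letter denotes the space of holomorphic forms of weight $k$ and arbitrary level in $\pi$, viewed as functions on $G(\Q)\backslash G(\A)$. This is an irreducible representation $\otimes\pi_q$ of $G(\A_f)$, and each $\pi_q$ is tempered by Deligne's theorem. The group $G_\Q=\mathrm{Gal}(\bar\Q/\Q)$ acts on these representations by conjugating newforms. We call $\pi$ \emph{nearly ordinary} if $a_p(\pi\otimes\chi)$ is a $p$-adic unit for some Dirichlet character $\chi$. This property is preserved by twisting and by duality.

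Let $\psi_k$ be the normalised matrix coefficient on $G(\R)$ of a holomorphic vector of weight $k$. It is square-integrable modulo the centre, and $\psi_\ell\psi_m=\psi_{\ell+m}$.

\subsection{Trilinear periods}

Fix weights $\ell,m\ge2$ and a cuspidal representation $\pi_0$ of weight $k=\ell+m$. Let $\pi,\pi'$ be cuspidal of weights $\ell,m$, with central characters $\omega,\omega'$ whose product is the central character of $\pi_0$.

\begin{definition}
We say that $\pi$ and $\pi'$ are \emph{linked} if $\int_X\bar\phi\,v\,w\neq0$ for some $\phi\in\pi_0$, $v\in\pi$ and $w\in\pi'$.
\end{definition}

Equivalently, the map $\pi\otimes\pi'\to\pi_0$ given by multiplication followed by projection is non-zero. Multiplication of modular forms and the action of $G(\A_f)$ are algebraic over $\Q$, so this property is preserved when the three representations are conjugated by the same element of $G_\Q$. By the theorem of Harris and Kudla \cite{HK},
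\begin{equation}\label{eq:HK}
\pi\text{ and }\pi'\text{ are linked}\quad\Longrightarrow\quad L(\tfrac12,\pi_0^\vee\times\pi\times\pi')\ne0 .
\end{equation}

Let $q\ne p$ be a prime and $U_q\subset G(\Z_q)$ an open subgroup. For a tempered representation $\sigma$ of $G(\Q_q)$ put $\psi_\sigma(g)=\sum_v\langle\sigma(g)v,v\rangle$, where $v$ runs over an orthonormal basis of $\sigma^{U_q}$. For tempered $\sigma,\sigma'$ with central characters $\omega_q,\omega_q'$, let $\epsilon(\sigma,\sigma')=\pm1$ be the root number of $\pi_{0,q}^\vee\times\sigma\times\sigma'$, and put
$$I_q(\sigma,\sigma')=\int_{\bG(\Q_q)}\bar\psi_{\pi_{0,q}}\,\psi_\sigma\,\psi_{\sigma'}\,dg .$$
We use the following known facts.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item[(a)] The integral $I_q$ converges absolutely and is continuous in $(\sigma,\sigma')$. It is non-negative, and does not decrease when $U_q$ shrinks.
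\item[(b)] It is positive for small enough $U_q$ if and only if $\epsilon(\sigma,\sigma')=+1$. This holds whenever one of the three representations is a principal series.
\item[(c)] If the three representations are unramified and $U_q=G(\Z_q)$, then $I_q>0$.
\end{enumerate}
\end{proposition}

For (a) see \cite[Proposition 1.1]{II} and \cite[\S6.2]{SV}. Part (b) combines Prasad's theorem \cite{Pr1,Pr2} with \cite[Theorem 6.4.1]{SV}, and (c) is \cite[Lemma 2.2]{Ic}.

\subsection{Thin and thick sets}

Fix $N$ prime to $p$ such that $\pi_0$, $\omega$ and $\omega'$ are unramified outside $Np$. From now on $\omega$ and $\omega'$ are fixed, and are assumed trivial on $1+p\Z_p$.

A tempered representation $\sigma$ of $G(\Q_q)$ contains an irreducible representation $\vartheta$ of an open, compact modulo centre subgroup, with the following property: every infinite-dimensional irreducible representation containing $\vartheta$ is either $\sigma$ or a principal series. If $\sigma$ is supercuspidal, take an inducing datum. If $\sigma$ is a twist of the Steinberg representation, take the character by which the normaliser of an Iwahori subgroup acts on the (twisted) Iwahori-fixed line. If $\sigma$ is a principal series, take a type for its inertial class (see \cite{BH}). We call $\vartheta$ a \emph{type} for $\sigma$.

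\begin{definition}
A \emph{block} is the set $\cF$ of all cuspidal $\pi$ of weight $\ell$ and central character $\omega$, unramified outside $Np$, such that $\pi_q$ contains a given type $\vartheta_q$ for each $q\mid N$. Let $\Omega_q^+$ be the compact set of tempered representations with central character $\omega_q$ containing $\vartheta_q$. Define $\cF'$ and $\Omega_q'^+$ likewise for $(m,\omega')$. The pair $(\cF,\cF')$ is \emph{admissible} if $\epsilon=+1$ on $\Omega_q^+\times\Omega_q'^+$ for all $q\mid N$.
\end{definition}

The members of a block have bounded tame conductor. A block is stable under an open subgroup of $G_\Q$, since the types are defined over a number field.

\begin{lemma}\label{lem:blocks}
The pairs $(\pi,\pi')$ of tame conductors dividing $N$ with $\epsilon(\pi_q,\pi'_q)=+1$ for all $q\mid N$ lie in finitely many admissible products $\cF\times\cF'$.
\end{lemma}

\begin{proof}
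With given central character and bounded conductor there are finitely many discrete series and finitely many inertial classes of principal series. So finitely many types suffice. Suppose that $\epsilon(\sigma,\sigma')=+1$ and that $\sigma_1,\sigma_1'$ contain the types chosen for $\sigma,\sigma'$. Then either $(\sigma_1,\sigma_1')=(\sigma,\sigma')$, or one of $\sigma_1,\sigma_1'$ is a principal series. In both cases $\epsilon(\sigma_1,\sigma_1')=+1$.
\end{proof}

For a set $\cA$ of cuspidal representations of weight $\ell$, central character $\omega$ and bounded tame conductor, consider the representation of $P_1/P_n$
$$\cA_n=\bigoplus_{\pi\in\cA}\pi_p^{P_n}.$$

\begin{definition}
The set $\cA$ is \emph{thin} if $\dim\cA_n=O(p^{2n})$. It is \emph{thick} if, for some integer $c$, there are $P_1$-equivariant maps $\cA_n^{\oplus c}\to\C[P_1/P_n]$ with cokernels of dimension $O(p^{2n})$.
\end{definition}

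Thinness is preserved by finite unions and by Galois conjugation. A thick set is not thin, and remains thick after removing a thin set.

\begin{lemma}\label{lem:CM}
The CM representations in a block form a thin set.
\end{lemma}

\begin{proof}
Only finitely many imaginary quadratic fields occur. If $\pi$ is induced from a Hecke character and $\pi_p^{P_n}\ne0$, then the conductor of that character has norm $O(p^{2n})$. Its infinity type and its restriction to $\A^\times$ are prescribed, which leaves $O(p^n)$ possibilities. In each case $\dim\pi_p^{P_n}\le(p+1)p^{n-1}$.
\end{proof}

\subsection{Hida families}

Let $\hg$ be a primitive Hida family and $y$ an arithmetic point of weight $\ell$. Let $\pi(\hg_y)$ be the representation attached to $\hg_y$. Let $\varepsilon_y$ be the character of $p$-power order and conductor that agrees on $1+p\Z_p$ with its central character, and put
$$\pi_y=\pi(\hg_y)\otimes\varepsilon_y^{-1/2}.$$
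For fixed $\ell$, the tame conductor and the central character of $\pi_y$ do not depend on $y$, and the latter is trivial on $1+p\Z_p$.

\begin{theorem}[Hida \cite{Hi1,Hi2}]\label{thm:Hida}
If $\hg$ does not have complex multiplication, then the degree
$e(y)=[\Q(\mu_{p^\infty})(\hg_y):\Q(\mu_{p^\infty})]$
of the Hecke field is unbounded on every infinite set of arithmetic points of fixed weight.
\end{theorem}

\begin{lemma}\label{lem:conj}
Suppose that $\hg$ does not have complex multiplication. Let $\cA$ be a thin set which is stable under an open subgroup of $G_\Q$. Then $\pi_y\in\cA$ for only finitely many $y$ of weight $\ell$.
\end{lemma}

\begin{proof}
Suppose that $\pi_y\in\cA$ and that $\varepsilon_y$ has conductor $p^n$ with $n\geq2$. The Hecke field of $\hg_y$ contains the values of $\varepsilon_y$. Hence $\hg_y$ has $\gg p^ne(y)$ conjugates under the given open subgroup.

The component of $\pi_y$ at $p$ is induced from two characters whose restrictions to $1+p\Z_p$ are $\varepsilon_y^{\pm1/2}$. So each conjugate of $\pi_y$ arises from at most two conjugates of $\hg_y$, and its space of $P_n$-invariants at $p$ has dimension $(p+1)p^{n-1}$. It follows that $\dim\cA_n\gg p^{2n}e(y)$. Thus $e(y)$ is bounded on the set of such $y$, and Theorem \ref{thm:Hida} applies.
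\end{proof}

\section{The vanishing locus in the Hecke algebra}\label{sec:padic}

\subsection{Completed cohomology}

Fix a block $\cF$. Let $E/\Q_p$ be a sufficiently large finite extension, with ring of integers $\cO$. The ring $\Lambda_P=\cO[[P_1]][1/p]$ is a noetherian domain, and has a skew field of fractions $\mathscr K$. Harris's theorem \cite{Har} (see \cite[\S2]{CE}) states that a finitely generated $\Lambda_P$-module $M$ with $\mathscr K\otimes M=0$ has coinvariants of dimension
\begin{equation}\label{eq:Harris}
\dim_EM_{P_n}=O(p^{2n}).
\end{equation}

\begin{lemma}\label{lem:M}
There are a finitely generated $\Lambda_P$-module $M$ and a profinite commutative $\cO$-algebra $\T$, acting on $M$ by $\Lambda_P$-endomorphisms, with the following properties.
\begin{enumerate}
\item[(a)] Each $\pi\in\cF$ defines a continuous homomorphism $t\mapsto t(\pi)$ from $\T$ to $\bar\Q_p$. For $(n,Np)=1$, the function $\pi\mapsto a_n(\pi)$ is given by an element of $\T$.
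\item[(b)] As a $\T[P_1]$-module, $M_{P_n}\otimes\bar\Q_p$ is the direct sum of a module of dimension $O(p^{2n})$ and of $\bigoplus_{\pi\in\cF}(\pi_p^{P_n})^{\oplus c(\pi)}$. Here $\T$ acts on each summand through $\pi$, and the integers $c(\pi)\geq 1$ are bounded.
\end{enumerate}
In particular $\cF_n$ embeds in a bounded number of copies of $\C[P_1/P_n]$.
\end{lemma}

\begin{proof}
Choose a tame level $U=\prod_{q\ne p}U_q$, maximal outside $N$, with $U_q\subset\ker\vartheta_q$ for $q\mid N$. Let $Y_n$ be the open modular curve of level $U\cdot(1+p\Z_p)P_n$, where $1+p\Z_p$ is central. Then $Y_n\to Y_1$ is a covering with group $P_1/P_n$. Let $\mathcal V$ be the local system $\mathrm{Sym}^{\ell-2}\cO^2$, and let $M_0=\varprojlim H^1(Y_n,\mathcal V)$, the limit being taken along the trace maps.

The curve $Y_1$ is homotopy equivalent to a finite graph. The cochain complexes of the $Y_n$ are therefore the $P_n$-coinvariants of a single complex $C^0\to C^1$ of finite free $\cO[[P_1]]$-modules. So $M_0$ is the cokernel of this map, and $(M_0)_{P_n}=H^1(Y_n,\mathcal V)$.

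Let $\T$ be the closure in $\prod_n\mathrm{End}\,H^1(Y_n,\mathcal V)$ of the $\cO$-algebra generated by the $T_q$ with $q\nmid Np$. The character $\omega$ and the types $\vartheta_q$ define an idempotent in the Hecke algebra away from $p$, and we let $M$ be its image in $M_0[1/p]$. Both assertions follow from the Eichler--Shimura isomorphism. The Eisenstein part has dimension at most the number of cusps, which is $O(p^{2n})$. The integers $c(\pi)$ are bounded because $\dim\sigma^{U_q}$ is bounded for irreducible $\sigma$.
\end{proof}

Call a subset of $\cF$ \emph{closed} if it is the common zero set of a collection of elements of $\T\otimes_\cO\bar\Q_p$.

\begin{proposition}\label{prop:components}
There are finitely many thick subsets $\cC_1,\dots,\cC_s$ of $\cF$ such that every closed subset of $\cF$ either is thin or contains some $\cC_i$.
\end{proposition}

\begin{proof}
The space $V=\mathscr K\otimes M$ is finite-dimensional over $\mathscr K$ and carries a commuting action of $\T$. Its length as a $(\mathscr K,\T)$-module is at most $\dim_{\mathscr K}V$, and this dimension does not change when $E$ is enlarged. Enlarge $E$ so that the length is maximal. The composition factors of $V$ then remain simple under every further finite extension of $E$.

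Let $V_1,\dots,V_s$ be the simple quotients of $V$ up to isomorphism. Let $\mathfrak p_i$ be the annihilator of $V_i$ in $\T[1/p]$, and let $\cC_i\subset\cF$ be its zero set. Since $\mathscr K\otimes(M/\mathfrak p_iM)\ne0$, clearing denominators gives a non-zero homomorphism $M/\mathfrak p_iM\to\Lambda_P$. Its cokernel is torsion. Taking $P_n$-coinvariants and using \eqref{eq:Harris} and Lemma \ref{lem:M}(b), we see that $\cC_i$ is thick.

Now let $Z$ be a closed set containing no $\cC_i$. Choose $L_i\in\T\otimes\bar\Q_p$ vanishing on $Z$ but not on $\cC_i$. These elements are defined over a finite extension $E'$ of $E$; let $I$ be the ideal of $\T\otimes E'$ which they generate. Every simple quotient of $V\otimes E'$ is isomorphic to some $V_i\otimes E'$. The annihilator $\mathfrak p_i\otimes E'$ of this module does not contain $L_i$. Hence $I(V\otimes E')=V\otimes E'$, that is, $(M\otimes E')/I$ is torsion. By \eqref{eq:Harris} and Lemma \ref{lem:M}(b), $Z$ is thin.
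\end{proof}

\subsection{Interpolation of periods}

For $\pi'$ of weight $m$, let $Z(\pi')$ be the set of $\pi\in\cF$ which are not linked to $\pi'$.

\begin{proposition}\label{prop:closed}
If $\pi_0$ is nearly ordinary, then $Z(\pi')$ is closed.
\end{proposition}

\begin{proof}
Let $\pi_*\in\cF$ be linked to $\pi'$. We must find an element of $\T\otimes\bar\Q_p$ which vanishes on $Z(\pi')$ but not at $\pi_*$.

Twisting $\pi_0$ and $\pi'$ by the same character does not affect linking, so we may assume that $a_p(\pi_0)$ is a unit. As $k>2$, the representation $\pi_{0,p}$ is then a principal series. It carries a non-zero functional $j$ with
$$j\circ\pi_{0,p}(n(b)a(y))=\chi(y)|y|^{1/2}j,$$
where $\chi$ is unitary and unramified, and $\alpha=p^{(k-1)/2}\chi(p)$ is a $p$-adic unit. On vectors fixed by $n(\Z_p)$ one has $j\circ U_p=\alpha j$. The product map $\pi_*\otimes\pi'\to\pi_0$ is surjective. Composing it with $j$ gives a non-zero map
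$$B:\pi_*\otimes\pi'\longrightarrow\textstyle\bigotimes_{q\ne p}\pi_{0,q}.$$

Let $v=\sum_{(n,Np)=1}a_n(\pi_*)\mathsf q^n\in\pi_*$. We claim that $B(v\otimes\pi')\ne0$. The component of $v$ at $p$ is the characteristic function of $\Z_p^\times$ in the Kirillov model. Its translates under the Borel subgroup span the kernel of the map from $\pi_{*,p}$ to its Jacquet module. Away from $p$, the translates of $v$ span everything. If the claim were false, $B$ would therefore factor through the Jacquet module of $\pi_{*,p}$. Being invariant under $n(\Q_p)$, it would also factor through that of $\pi'_p$. By temperedness, the eigenvalues of $a(p)$ on the tensor product of these two modules have absolute value at most $p^{-1}$. But $a(p)$ acts on $j$ with absolute value $p^{-1/2}$, and the claim follows.

Choose $w\in\pi'$ with $B(v\otimes w)\ne0$. By averaging, we may assume that $w$ is fixed by $n(\Z_p)a(\Z_p^\times)$ and is an eigenvector for $a(\hat\Z^\times)$. After twisting $\pi_0$ and $\pi'$ by a character unramified at $p$, it is fixed by $a(\hat\Z^\times)$. It is also fixed by $n(d\hat\Z)$ for some $d$ prime to $p$. Translate $v$ and $w$ by $a(d^{-1})\in G(\A_f)$. Then $w$ becomes a classical form on some group $\Gamma_1(N'p^{r})$, and $v$ becomes a multiple of $v_{\pi_*}$, where
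$$v_\pi=\sum_{(n,Np)=1}a_n(\pi)\,\mathsf q^{dn}\in\pi .$$
By linearity we may take the Fourier coefficients of $w$ in the ring of integers of a number field. Since $B(v_{\pi_*}\otimes w)\neq0$, the $\pi_0$-component of $v_{\pi_*}w$ has a non-zero projection to the generalised $\alpha$-eigenspace of $U_p$. So $e(v_{\pi_*}w)$ has a non-zero $\pi_0$-component, where $e=\lim U_p^{i!}$ is the ordinary projector.

As $\pi$ varies in $\cF$, the forms $v_\pi w$ have a fixed nebentypus and a fixed tame level. The operator $U_p$ lowers the power of $p$ in the level as long as the nebentypus allows it. Hence all the forms $e(v_\pi w)$ lie in one finite-dimensional space of cusp forms over $\bar\Q_p$. Choose a linear form $\lambda$ on this space which factors through the projection to $\pi_0$ and does not kill $e(v_{\pi_*}w)$. It is a finite linear combination $\sum c_na_n(\cdot)$ of Fourier coefficients, and we may take the $c_n$ integral. Then
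$$\lambda(e(v_\pi w))=\lim_{i\to\infty}\sum_n c_n\,a_{np^{i!}}(v_\pi w).$$
By Lemma \ref{lem:M}(a), the $i$-th term of this sequence is $L_i(\pi)$ for some $L_i\in\T\otimes\cO'$, where $\cO'$ is a fixed finite extension of $\cO$. This ring is compact, so the $L_i$ have a limit point $L$. It satisfies $L(\pi)=\lambda(e(v_\pi w))$ for all $\pi\in\cF$. Thus $L(\pi_*)\ne0$, while $L$ vanishes on $Z(\pi')$.
\end{proof}

\section{Periods over thick sets}\label{sec:thick}

This section proves the following theorem, in which $\pi_0$ need not be nearly ordinary.

\begin{theorem}\label{thm:thick}
Let $(\cF,\cF')$ be an admissible pair of blocks, and let $\cA\subset\cF$ and $\cA'\subset\cF'$ be thick. Then some $\pi\in\cA$ is linked to some $\pi'\in\cA'$.
\end{theorem}

By Lemma \ref{lem:CM} we may assume that $\cA$ and $\cA'$ contain no CM representations. By Proposition \ref{prop:local} and compactness, we may fix a tame level $U=\prod_{q\ne p}U_q$, maximal outside $N$, such that
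\begin{equation}\label{eq:U}
I_q>0\quad\text{on }\Omega_q^+\times\Omega_q'^+\quad\text{for all }q\mid N.
\end{equation}
Objects attached to $\cA$ have analogues for $\cA'$, denoted with a prime. Central characters cancel in all the products that we integrate over $X$ or $\bG$.

\subsection{Kernel functions}

Let $S_n=\bigoplus_{\pi\in\cA}\pi^{UP_n}$, and let $v$ run over an orthonormal basis of $S_n$ adapted to this decomposition. For $x,y\in G(\A)$, $g\in G(\A^p)$ and $u\in P_1$, put
$$K_n(x,y)=\sum_v\overline{v(x)}\,v(y),\qquad\Theta_n(g,u)=\sum_v\langle R(gu)v,v\rangle .$$
Let $\hgt(x)$ be the imaginary part of the image of $x\in X$ in the standard fundamental domain for $\SL_2(\Z)$. For a function $\xi$ on $X$ put $\E\xi(x)=\int_{[\SL_2]}\xi(sx)\,ds$. The operator $\E$ is the orthogonal projection onto the closed span of the characters $\chi\circ\det$.

\begin{lemma}\label{lem:kernel}
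\begin{enumerate}
\item[(a)] $\iint_{X\times X}|K_n|^2=\dim S_n\ll d_n$.
\item[(b)] For $g$ in a compact set $C$, one has $\int_{P_1}|K_n(x,xgu)|^2du\ll_Cd_n\hgt(x)$.
\item[(c)] The image under $\E$ of $x\mapsto K_n(x,xgu)$ is the constant $\Theta_n(g,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the last assertion of Lemma \ref{lem:M}. For (c), the coefficient of a non-trivial character $\chi\circ\det$ is $\sum_v\langle\bar\chi\cdot R(gu)v,v\rangle$. It vanishes because $\pi\otimes\bar\chi\not\simeq\pi$ for $\pi\in\cA$.

For (b), the function $\xi=K_n(x,\cdot)$ lies in $S_n$ and $\|\xi\|^2=K_n(x,x)$. By the sub-mean value inequality, $|\xi(y)|^2\ll\int_{C_0}|\xi(yb)|^2db$ for a fixed compact neighbourhood $C_0$ of the identity in $\bG(\A^p)$. The map $(g,u)\mapsto xgu$ from $CC_0\times P_1$ to $X$ has fibres of size $O(\hgt(x))$. So the integral in (b) is $\ll\hgt(x)K_n(x,x)$.

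It remains to show that $K_n(x,x)\ll d_n$, or equivalently that $\sup|\xi|^2\ll d_n\|\xi\|^2$ for all $\xi\in S_n$. Such a $\xi$ is given by boundedly many classical cusp forms on $\Gamma(N'p^n)$, with $N'$ fixed, and this group has index $\asymp d_n$. At points of height at most $N'p^n$ the injectivity radius is bounded below, so the sub-mean value inequality gives the bound. Above that height it follows from the maximum principle, applied to the quotient of the form by the local parameter at the cusp.
\end{proof}

We shall examine $K_n$ near the set of pairs that differ only away from $p$. Put $\cG=X\times\bG(\A^p)$. For compact $D\subset\cG$, the map
\begin{equation}\label{eq:iota}
D\times P_r\longrightarrow X\times X,\qquad(x,g,u)\longmapsto(x,xgu)
\end{equation}
is injective and measure-preserving once $r$ is large. Indeed, a failure of injectivity gives a non-trivial $\gamma\in\bG(\Q)$ which lies in a finite set depending only on $D$, and whose image in $\bG(\Q_p)$ is close to $1$ when $r$ is large. In particular $(x,g)\mapsto(x,xg)$ is injective on $\cG$, and we identify $\cG$ with its image in $X\times X$.

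Fix a non-principal ultrafilter on the positive integers. Write $\Lim=\lim_r\lim_n$ for the iterated limit along it, in which $n$ goes to infinity first. Let $\cH$ be the corresponding Hilbert space ultraproduct of the spaces $L^2(\cG\times P_r)$ of functions with central character $\omega$ in the variable $g$. Its elements are bounded families $(\xi_{r,n})$ modulo null families, and its inner product is $\Lim\langle\xi_{r,n},\xi_{r,n}'\rangle$. Put
$$\kappa_{r,n}(x,g,u)=d_n^{-1/2}K_n(x,xgu)\qquad(u\in P_r).$$
For compact $D$, the family $(1_D\kappa_{r,n})$ defines an element of $\cH$. By \eqref{eq:iota} and Lemma \ref{lem:kernel}(a), its norm is bounded independently of $D$. As $D$ increases these elements have orthogonal increments, so they converge to a vector $\kappa\in\cH$.

\begin{proposition}\label{prop:QE}
For every compact $C\subset\bG(\A^p)$, the vector $1_C\kappa$ is represented by the functions $d_n^{-1/2}1_C(g)\Theta_n(g,u)$, which do not depend on $x$.
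\end{proposition}

\begin{proof}
Let $\E$ act through the variable $x$. We first show that $\kappa^0=\kappa-\E\kappa$ is zero.

Choose a prime $q\nmid Np$ with $\omega_q=1$, and write $\bG_q=\bG(\Q_q)$ and $\bar K=\bG(\Z_q)$. The formula
$$\Pi(a,b)\xi(x,g,u)=\xi(xa,a^{-1}gb,u)$$
defines a unitary action of $\bG_q\times\bG_q$ on each $L^2(\cG\times P_r)$, commuting with $\E$. Let $T_1$ and $T_2$ be the actions of the normalised Hecke operator $q^{-1/2}1_{\bar Ka(q)\bar K}$ through the two factors. They are commuting bounded self-adjoint operators on $\cH$.

The Hecke operator acts on each $\pi\in\cA$ by a real scalar, so $T_1\kappa_{r,n}=T_2\kappa_{r,n}$. Since $T_1$ and $T_2$ move supports by a bounded amount, $T_1\kappa=T_2\kappa$. Hence $\kappa^0$ is fixed by the unitary operators $W_j=\exp(ijT_1)\exp(-ijT_2)$ for $j\in\Z$.

On vectors fixed by $\bar K\times\bar K$ we have $W_j=\Pi(c_j\otimes c_{-j})$, where $c_j\in L^1(\bar K\backslash\bG_q/\bar K)$ has spherical transform $t\mapsto e^{ijt}$ on $[-2,2]$. The spherical Plancherel measure is an absolutely continuous probability measure. So $\|c_j\|_2=1$, and $c_j\to0$ pointwise by the Riemann--Lebesgue lemma.

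Let $D=\{\hgt\le h_0\}\times C_1$, with $C_1$ compact and bi-invariant under $\bar K$, and put $\xi=(1-\E)(1_D\kappa_{r,n})$. As a function of $x$, it is invariant under $\bar K\cap g\bar Kg^{-1}$. It is therefore invariant under an open subgroup $\bar K'$ of $\bar K$ depending only on $C_1$. The known bounds towards the Ramanujan conjecture (see \cite{COU}) give a function $\Upsilon\le1$ on $\bG_q$, tending to $0$ at infinity, such that
$$|\langle R(a)\xi_1,\xi_2\rangle|\le\Upsilon(a)\|\xi_1\|\,\|\xi_2\|$$
for all $\bar K'$-invariant $\xi_1,\xi_2\in L^2(X)$ killed by $\E$. For $g\in\bG_q$, let $\beta(g)$ be the $L^2$-norm of $\xi$ in all the remaining variables. Then
$$|\langle\Pi(a,b)\xi,\xi\rangle|\le\Upsilon(a)\int\beta(a^{-1}gb)\beta(g)\,dg .$$
Substitute $g'=a^{-1}gb$ for $b$ and apply the Cauchy--Schwarz inequality in $a$. This gives
$$|\langle W_j\xi,\xi\rangle|\le\|\beta\|_1^2\,\|c_j\Upsilon\|_2\,\|c_{-j}\|_2\ll_{C_1}\|\xi\|^2\,\|c_j\Upsilon\|_2 .$$
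The bound is uniform in $r$ and $n$, and $\|c_j\Upsilon\|_2\to0$ as $j\to\infty$. The vectors $(1-\E)1_D\kappa$ approximate $\kappa^0$, so $\|\kappa^0\|^2=\langle W_j\kappa^0,\kappa^0\rangle\to0$. Thus $\kappa=\E\kappa$.

It follows that $1_C\kappa$ is the limit, as $h_0\to\infty$, of the vectors represented by $\E(1_{\{\hgt\le h_0\}\times C}\,\kappa_{r,n})$. By Lemma \ref{lem:kernel}(c), such a function differs from $d_n^{-1/2}1_C\Theta_n$ by $\E(1_{\{\hgt>h_0\}\times C}\,\kappa_{r,n})$. By Lemma \ref{lem:kernel}(b) and Minkowski's inequality, the latter has norm $\ll_C\int_{h_0}^\infty t^{1/2}\,t^{-2}dt$, uniformly in $r$ and $n$. This tends to $0$.
\end{proof}

\subsection{Random walks}

Fix a unit vector $\phi_p\in\pi_{0,p}$, and let $\phi$ run over an orthonormal basis of the $U$-invariant vectors of $\pi_0$ with component $\phi_p$ at $p$. Put
$$\Psi(x,y)=\sum_\phi\phi(x)\overline{\phi(y)},\qquad\Phi(x,g)=\int_{[\SL_2]}\Psi(sx,sxg)\,ds\quad(g\in G(\A^p)).$$
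Then $\Phi$ is bounded and continuous. Writing $\psi_{\pi_0}=\prod_{q\ne p}\psi_{\pi_{0,q}}$, we have
\begin{equation}\label{eq:mean}
\int_X\Phi(x,g)\,dx=\bar\psi_k(g_\infty)\,\bar\psi_{\pi_0}(g_f).
\end{equation}
Let $\nu$ be a symmetric probability measure on $\SL_2(\Q_p)$ with locally constant, compactly supported density, whose support generates the group. Put
$$\Psi_t(x,y)=\frac1t\sum_{i=0}^{t-1}\int\Psi(xs,ys)\,d\nu^{*i}(s).$$
Each $\Psi_t$ is a finite sum of functions $\phi_1(x)\overline{\phi_2(y)}$ with $\phi_1,\phi_2\in\pi_0$, and $|\Psi_t|\le\sup|\Psi|$.

We need the following special case of the $S$-adic theorem of Benoist and Quint \cite[\S1.2]{BQ}.

\begin{theorem}\label{thm:BQ}
Let $\mathbb G$ be a product of copies of $\SL_2(\R)\times\SL_2(\Q_p)$, and let $\Lambda$ be a lattice in $\mathbb G$. Let $\Delta\subset\mathbb G$ be the image of $\SL_2(\Q_p)$ under an algebraic embedding in the $p$-adic factors. For every $o\in\Lambda\backslash\mathbb G$, the closure of $o\Delta$ is an orbit $oH$ of a closed subgroup $H\supset\Delta$, carrying an $H$-invariant probability measure. The measures $\frac1t\sum_{i<t}\delta_o*\nu^{*i}$ converge weakly to this measure.
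\end{theorem}

\begin{lemma}\label{lem:walk}
The functions $\Psi_t$ converge pointwise. The limit $\Psi_\infty$ is $\Phi(x,g)$ at the point $(x,xg)$ of $\cG$, and is $0$ outside $\cG$.
\end{lemma}

\begin{proof}
Fix $x,y\in G(\A)$ and put $h=y_px_p^{-1}$. By strong approximation, $(s_1,s_2)\mapsto\Psi(s_1x,s_2y)$ is a bounded continuous function on $\Gamma^2\backslash(\SL_2(\R)\times\SL_2(\Q_p))^2$, for a congruence subgroup $\Gamma$ of $\SL_2(\Z[1/p])$. For $s\in\SL_2(\Q_p)$ we have $(xs,ys)=(s_1x,hs_1h^{-1}y)$ with $s_1=x_psx_p^{-1}$. So $\Psi_t(x,y)$ is the average of this function along a random walk on
$$\Delta=\{(s,hsh^{-1}):s\in\SL_2(\Q_p)\},$$
started at the identity coset.

If $y=xg$ with $g\in G(\A^p)$, then $h=1$ and the walk takes place on a single factor. There the orbit of $\SL_2(\Q_p)$ is dense, so Theorem \ref{thm:BQ} gives the limit $\Phi(x,g)$.

In general let $H$ be as in Theorem \ref{thm:BQ}, and put $H_p=H\cap\SL_2(\Q_p)^2$, a normal subgroup of $H$ containing $\Delta$. The intersection of $H_p$ with the second factor is normal in $\SL_2(\Q_p)$. Hence either $H_p=\SL_2(\Q_p)^2$ or $H_p\subset\Delta\cdot(1,\pm1)$. In the first case the limit is $0$, because $\pi_{0,p}$ has no non-zero $\SL_2(\Q_p)$-invariant functional. It remains to show that in the second case $h\in\Q_p^\times G(\Q)$, which means that $(x,y)\in\cG$.

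In that case $H$ normalises the commutator subgroup $\Delta$ of $H_p$. So every $(\gamma_1,\gamma_2)\in H\cap\Gamma^2$ satisfies
\begin{equation}\label{eq:h}
h\gamma_1=\pm\gamma_2h .
\end{equation}
Suppose that $c\in M_2(\Q_p)$ commutes with all these $\gamma_1$. Conjugating $c$ by the first $p$-adic coordinate sends the invariant measure on $(H\cap\Gamma^2)\backslash H$ to an $\SL_2(\Q_p)$-invariant probability measure on the conjugacy class of $c$. A non-scalar matrix is carried to infinity by a one-parameter unipotent subgroup, so recurrence forces $c$ to be scalar. The linear equations \eqref{eq:h} therefore determine $h$ up to a scalar. Their coefficients are rational, so $h\in\Q_p^\times G(\Q)$.
\end{proof}

Integration over $\cG\times P_r$, followed by $\Lim$, gives a bounded bilinear pairing $(\xi,\xi')\mapsto(\Phi\xi,\xi')$ on $\cH\times\cH'$.

\begin{proposition}\label{prop:zero}
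If no member of $\cA$ is linked to a member of $\cA'$, then $(\Phi\kappa,\kappa')=0$.
\end{proposition}

\begin{proof}
For $\phi_1,\phi_2\in\pi_0$ we have
$$\iint\phi_1(x)\overline{\phi_2(y)}K_n(x,y)K_n'(x,y)\,dx\,dy=\sum_{v,w}\overline{\int_X\bar\phi_1vw}\ \int_X\bar\phi_2vw=0 .$$
Hence $\iint\Psi_tK_nK_n'=0$ for all $t$ and $n$. The positive measures
$$\mu_n=d_n^{-1}(|K_n|^2+|K_n'|^2)\,dx\,dy$$
on $X\times X$ have bounded mass. Let $\mu$ be their limit along the ultrafilter, as functionals on continuous functions vanishing at infinity. It is a finite measure.

Let $\beta:\cG\to[0,1]$ be continuous with compact support. For large $r$, use \eqref{eq:iota} to define $\Phi_r(x,xgu)=\beta(x,g)\Phi(x,g)$ for $u\in P_r$, and extend $\Phi_r$ by zero. Then $|\Phi_r-\Psi_t|$ is continuous and vanishes at infinity, and
$$\Big|\int_{\cG\times P_r}\beta\Phi\,\kappa_{r,n}\kappa'_{r,n}\Big|=d_n^{-1}\Big|\iint(\Phi_r-\Psi_t)K_nK_n'\Big|\le\int|\Phi_r-\Psi_t|\,d\mu_n .$$
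Let $n$, then $t$, then $r$ go to infinity. The functions $\Phi_r$ are uniformly bounded, and converge pointwise to $\beta\Phi$ on $\cG$ and to $0$ outside $\cG$. By Lemma \ref{lem:walk} and dominated convergence,
$$|(\beta\Phi\kappa,\kappa')|\le\sup|\Phi|\int_{\cG}(1-\beta)\,d\mu .$$
Now let $\beta$ increase to $1$.
\end{proof}

\subsection{Positivity}

For $q\ne p$, let $\Omega_q$ be the compact space of tempered representations of $G(\Q_q)$ with central character $\omega_q$ and a non-zero $U_q$-fixed vector. Let $\Pl_q$ be the Plancherel measure on $\Omega_q$ (see \cite{Wa}). It is finite, and has mass $1$ if $q\nmid N$. Put $\Omega=\prod_{q\neq p}\Omega_q$ and $\Pl=\bigotimes\Pl_q$. Let $\Omega^+\subset\Omega$ be the closed subset where $\sigma_q\in\Omega_q^+$ for all $q\mid N$. For a finite measure $\rho$ on $\Omega$, set
$$\hat\rho(g)=\int_\Omega\prod_{q\ne p}\psi_{\sigma_q}(g_q)\,d\rho(\sigma)\qquad(g\in G(\A_f^p)).$$

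\begin{lemma}\label{lem:pos}
Let $\rho$ and $\rho'$ be non-zero finite positive measures on $\Omega^+$ and $\Omega'^+$. If $\hat\rho$ and $\hat\rho'$ are square-integrable modulo the centre, then
$$\int_{\bG(\A_f^p)}\bar\psi_{\pi_0}\,\hat\rho\,\hat\rho'\,dg>0 .$$
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the algebra of functions on $\Omega$ generated by the Bernstein centres of the groups $G(\Q_q)$. It separates points and is stable under complex conjugation, so it is dense in $C(\Omega)$. For $f\in\mathcal P$, write $\hat f$ for the transform of the measure $f\,\Pl$. It is compactly supported modulo the centre. With $\delta(\sigma)=\dim\sigma^U$, which lies between $1$ and a constant, the Plancherel formula gives
$$\|\hat f\|_2^2=\int|f|^2\delta\,d\Pl,\qquad\langle\hat\rho,\hat f\rangle=\int\bar f\,\delta\,d\rho .$$
Since $\hat\rho\in L^2$, it follows that $\rho=b\,\Pl$ with $0\le b\in L^2(\Pl)$. Moreover $\hat f\to\hat\rho$ in $L^2$ when $f\to b$ in $L^2$. Likewise $\rho'=b'\,\Pl'$.

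Define positive measures $\eta_q=I_q\cdot(\Pl_q\otimes\Pl_q')$ on $\Omega_q\times\Omega_q'$. For local functions $f,f'$ in the Bernstein centre, Fubini's theorem gives
$$\iint f\otimes f'\,d\eta_q=\int_{\bG(\Q_q)}\bar\psi_{\pi_{0,q}}\hat f\hat f' .$$
If $q\nmid N$ and $f'=1$, then $\hat f'$ is supported on $\Q_q^\times G(\Z_q)$, and the right side is $\hat f(1)=\int f\,d\Pl_q$. The same holds with $f$ and $f'$ exchanged. So for $q\nmid N$, $\eta_q$ is a probability measure with marginals $\Pl_q$ and $\Pl_q'$. The marginals of $\eta=\bigotimes\eta_q$ are therefore bounded by multiples of $\Pl$ and $\Pl'$. By continuity in $L^2\times L^2$ we obtain
$$\int\bar\psi_{\pi_0}\hat\rho\hat\rho'=\iint b\otimes b'\,d\eta .$$
It suffices to show that $\eta(A\times A')>0$, where $A=\{b>0\}\subset\Omega^+$ and $A'=\{b'>0\}\subset\Omega'^+$.

For a finite set $\Sigma$ of primes containing the divisors of $N$, write $\Omega=\Omega_\Sigma\times\Omega^\Sigma$, and similarly for the measures. Let $A_\sigma\subset\Omega^\Sigma$ be the fibre of $A$ over $\sigma\in\Omega_\Sigma$. By the martingale convergence theorem, for $\Sigma$ large the set
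$$A_\Sigma=\{\sigma:\Pl^\Sigma(A_\sigma)>2/3\}$$
has positive measure, and so does its analogue $A'_\Sigma$. Since $\eta^\Sigma$ has marginals $\Pl^\Sigma$ and $\Pl'^\Sigma$, we have $\eta^\Sigma(A_\sigma\times A'_{\sigma'})>1/3$ for all $(\sigma,\sigma')\in A_\Sigma\times A_\Sigma'$. Finally, $\eta_\Sigma$ has positive density on $A_\Sigma\times A'_\Sigma$, by \eqref{eq:U} and Proposition \ref{prop:local}(c). Hence $\eta(A\times A')\geq\frac13\eta_\Sigma(A_\Sigma\times A'_\Sigma)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thick}]
Let $r\le n$. For an irreducible representation $\tau$ of $P_r/P_n$, with character $\chi_\tau$, define a measure on $\Omega^+$ by
$$\rho_\tau=\frac1{d_r\dim\tau}\sum_{\pi\in\cA}\dim\mathrm{Hom}_{P_r}(\tau,\pi_p)\cdot\delta_{(\pi_q)_{q\ne p}} .$$
The restriction of $\C[P_1/P_n]$ to $P_r$ consists of $d_r$ copies of the regular representation. So the masses of the $\rho_\tau$ are uniformly bounded, by Lemma \ref{lem:M}. For $u\in P_r$ we have
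$$\Theta_n(g,u)=\psi_\ell(g_\infty)\,d_r\sum_\tau\dim\tau\cdot\chi_\tau(u)\,\hat\rho_\tau(g_f).$$
Choose $\tau$ at random with probability $(\dim\tau)^2/[P_r:P_n]$, and write $\mathbf E_{r,n}$ for the expectation. Orthogonality of characters gives
\begin{equation}\label{eq:orth}
\begin{aligned}
d_n^{-1}\int_{P_r}|\Theta_n|^2\,du&=|\psi_\ell(g_\infty)|^2\,\mathbf E_{r,n}|\hat\rho_\tau(g_f)|^2,\\
d_n^{-1}\int_{P_r}\Theta_n\Theta_n'\,du&=\psi_k(g_\infty)\,\mathbf E_{r,n}\big(\hat\rho_\tau(g_f)\hat\rho'_{\tau^\vee}(g_f)\big).
\end{aligned}
\end{equation}
Thickness of $\cA$ says that, for some $c$,
\begin{equation}\label{eq:mass}
\mathbf E_{r,n}\max\big(0,1-c\,\rho_\tau(\Omega^+)\big)=O(p^{2n}/d_n),
\end{equation}
and the same holds for $\cA'$.

The pair $(\rho_\tau,\rho'_{\tau^\vee})$ takes values in a compact metrisable space of pairs of measures. Apply $\Lim$ to its law. This yields a random pair $(\rho,\rho')$, with expectation denoted $\mathbf E$. By \eqref{eq:mass}, both measures are almost surely non-zero.

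The integrals of $|\hat\rho|^2$ and of $\bar\psi_{\pi_0}\hat\rho\hat\rho'$ over a compact set are continuous functions of $(\rho,\rho')$. So Proposition \ref{prop:QE} and the first line of \eqref{eq:orth} give
$$\|\psi_\ell\|_2^2\,\mathbf E\|\hat\rho\|_2^2=\|\kappa\|^2<\infty,$$
and similarly $\mathbf E\|\hat\rho'\|_2^2<\infty$. Proposition \ref{prop:QE}, formula \eqref{eq:mean}, the second line of \eqref{eq:orth} and dominated convergence now give
$$(\Phi\kappa,\kappa')=\|\psi_k\|_2^2\ \mathbf E\int_{\bG(\A_f^p)}\bar\psi_{\pi_0}\hat\rho\hat\rho'\,dg .$$
By Lemma \ref{lem:pos} the integral is almost surely positive. Hence $(\Phi\kappa,\kappa')\neq0$, and the theorem follows from Proposition \ref{prop:zero}.
\end{proof}

\section{Triple product $p$-adic $L$-functions and diagonal cycles}\label{sec:L}

\subsection{Central values}

From now on $\pi_0$ is nearly ordinary.

\begin{proposition}\label{prop:thin}
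Let $(\cF,\cF')$ be an admissible pair of blocks. The set $\cB$ of those $\pi'\in\cF'$ for which $Z(\pi')$ is not thin is itself thin.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:components} and \ref{prop:closed}, $\cB$ is the union of the finitely many sets
$$\cB_i=\{\pi'\in\cF':\pi'\text{ is linked to no member of }\cC_i\}.$$
By Proposition \ref{prop:closed} with the roles of $\cF$ and $\cF'$ exchanged, $\cB_i$ is an intersection of closed sets, hence closed. If it were not thin it would contain a thick set, by Proposition \ref{prop:components}. Since $\cC_i$ is thick, this would contradict Theorem \ref{thm:thick}.
\end{proof}

Together with \eqref{eq:HK} and Lemma \ref{lem:blocks}, this gives the following.

\begin{corollary}\label{cor:level}
Let $\pi$ and $\pi'$ range over the cuspidal representations of weights $\ell,m$, central characters $\omega,\omega'$ and tame conductors dividing $N$. For every $\pi'$ outside a thin set, the set of $\pi$ such that
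$$\epsilon(\pi_q,\pi'_q)=+1\ \text{ for all }q\mid N\qquad\text{and}\qquad L(\tfrac12,\pi_0^\vee\times\pi\times\pi')=0$$
is thin.
\end{corollary}

We now pass to Hida families. Write $\pi_y$ and $\pi'_z$ for the representations attached to $\hg$ and $\hh$ as in \S\ref{sec:back}.

\begin{theorem}\label{thm:hida}
Let $\hg$ and $\hh$ be primitive Hida families without complex multiplication. Let $y$ and $z$ range over their arithmetic points of weights $\ell$ and $m$. Let $\pi_0$ be nearly ordinary of weight $\ell+m$, with central character the product of those of $\pi_y$ and $\pi'_z$. Assume that the local root numbers of $\pi_0^\vee\times\pi_y\times\pi'_z$ at all primes $q\ne p$ are $+1$. Then, for all but finitely many $z$,
$$L(\tfrac12,\pi_0^\vee\times\pi_y\times\pi'_z)\ne0\quad\text{for all but finitely many }y.$$
\end{theorem}

\begin{proof}
By Lemma \ref{lem:blocks}, it suffices to treat the pairs $(\pi_y,\pi'_z)$ lying in one admissible product $\cF\times\cF'$. Linking and thinness are preserved by Galois conjugation. So the thin set $\cB$ of Proposition \ref{prop:thin} is stable under an open subgroup of $G_\Q$. By Lemma \ref{lem:conj}, it contains $\pi'_z$ for only finitely many $z$.

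For any other $z$, the set $Z(\pi'_z)$ is thin. It is stable under an open subgroup of $G_\Q$ that fixes $\pi_0$ and $\pi'_z$. By Lemma \ref{lem:conj} again, it contains $\pi_y$ for only finitely many $y$. We conclude by \eqref{eq:HK}.
\end{proof}

The theorem of the introduction is the case where $\pi_0^\vee$ is the appropriate twist of $\pi(\hf_x)$.

\subsection{The diagonal class}

Let $(\hf,\hg,\hh)$ be as in \cite{DR2}: three primitive, residually irreducible Hida families whose tame characters have trivial product. Let $\mathcal R$ be the completed tensor product of their coefficient rings, which we enlarge to be normal. It is finite and flat over the Iwasawa algebra $\Lambda^{\otimes3}=\Z_p[[T_1,T_2,T_3]]$.

For an arithmetic point $(x,y,z)$ of weights $(k,\ell,m)$ with even sum, let $L(x,y,z)$ be the central value of the self-dual twist of the triple product $L$-function, as in \cite[\S1.2]{Hs}. We choose the twist to be trivial when the wild characters are trivial and the three weights are congruent to $2$ modulo $2(p-1)$. Then $L(x,y,z)=L(\frac12,\pi_0^\vee\times\pi_y\times\pi'_z)$, where $\pi_0^\vee$ is a twist of $\pi(\hf_x)$ depending only on $x$, $\ell$ and $m$. The local root numbers at the primes $q\neq p$ do not depend on the point.

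We make Hsieh's assumptions:
\begin{itemize}
\item these local root numbers are all $+1$;
\item the greatest common divisor of the three tame levels is square-free;
\item the residual representation of $\hf$ is absolutely irreducible and $p$-distinguished.
\end{itemize}
We also normalise the triple as in \cite[\S3]{Hs}. This amounts to twisting by three Dirichlet characters with trivial product, and changes neither the $L$-values nor the triple tensor product of Galois representations. We shall quote three results.

\begin{enumerate}
\item[(1)] By \cite[Theorem A]{Hs}, there is an element $\mathcal L\in\mathcal R$ such that, for $k\ge\ell+m$, the value $\mathcal L(x,y,z)^2$ is an explicit multiple of $L(x,y,z)$. The multiplier is non-zero when the three representations are principal series at $p$.
\item[(2)] For the test vectors of \cite{Hs}, the function $\mathscr L_p^f\in\mathcal R$ of \cite[\S5]{DR2} has the same interpolation property at crystalline points. By the reciprocity law of \emph{loc.~cit.}, it is the image of the diagonal class $\boldsymbol\kappa(\hf,\hg,\hh)$ under an $\mathcal R$-linear map.
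\item[(3)] By \cite[Theorem 1.3]{DR1}, the value of $\mathscr L_p^f$ at a balanced crystalline point with weights greater than $2$ is a multiple of a coordinate of the $p$-adic Abel--Jacobi image of the generalised diagonal cycle $\Delta_{k,\ell,m}$. This coordinate lies in the isotypic component attached to $(\hf_x,\hg_y,\hh_z)$.
\end{enumerate}

\begin{theorem}\label{thm:final}
Assume in addition that neither $\hg$ nor $\hh$ has complex multiplication.
\begin{enumerate}
\item[(i)] The element $\mathcal L$ is not a zero divisor in $\mathcal R$. Moreover $\mathcal L(x,\cdot,\cdot)\ne0$ for every arithmetic point $x$ of weight at least $4$.
\item[(ii)] For all triples $(k,\ell,m)$ with $k\ge\ell+m$ and even sum, outside a set of density zero, $L(x,y,z)\ne0$ at every point with these weights and trivial wild characters.
\item[(iii)] The class $\boldsymbol\kappa(\hf,\hg,\hh)$ is not torsion over $\Lambda^{\otimes3}$.
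\item[(iv)] For all balanced triples $(k,\ell,m)$ of weights congruent to $2$ modulo $2(p-1)$, outside a set of density zero, the $(\hf_x,\hg_y,\hh_z)$-component of $\Delta_{k,\ell,m}$ has non-zero $p$-adic Abel--Jacobi image at every crystalline point with these weights. In particular this cycle has infinite order in the Chow group.
\end{enumerate}
\end{theorem}

\begin{proof}
If $x$ has weight $k\ge4$, apply Theorem \ref{thm:hida} with $\ell=2$ and $m=k-2$. By (1), $\mathcal L(x,\cdot,\cdot)\neq0$.

Now fix a character of weight $4$ in the first variable. Only finitely many points $x$ lie above it. By Theorem \ref{thm:hida} we can choose a wildly ramified character of weight $2$ in the third variable, and then one in the second, such that $\mathcal L$ is non-zero at every point of $\mathcal R$ above these three characters. The norm of $\mathcal L$ to $\Lambda^{\otimes3}$ is then a non-zero power series. This proves (i).

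The zero set of a non-zero element of $\Lambda^{\otimes3}$, viewed as a function of $(k,\ell,m)\in\Z_p^3$, is closed and has Haar measure zero. The triples of positive integers in it therefore have density zero. This proves (ii).

By (ii) and (2), there is a triple of weights above which $\mathscr L_p^f$ does not vanish at any point. So the norm of $\mathscr L_p^f$ is non-zero as well. Assertion (iii) now follows from the reciprocity law, and (iv) from the same density argument together with (3).
\end{proof}

\begin{remark}\label{rem:CM}
Some hypothesis on complex multiplication is necessary. Suppose that $\hg$ and $\hh$ have complex multiplication by the same field $K$. Suppose also that $\hf$ has trivial character, and that the primes dividing its tame level split in $K$ and do not divide the other two tame levels. Then all the finite local root numbers of the triple product are $+1$. For $k\geq\ell+m$, however, its $L$-function is the product of two self-dual Rankin--Selberg $L$-functions of $\hf_x$ over $K$, each of sign $-1$. In this case $\mathcal L=0$.
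\end{remark}

\end{document}
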